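\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\BB}{\mathbb B}
\newcommand{\GG}{\mathbb G}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bP}{\mathbf P}
\newcommand{\bx}{\mathbf x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
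\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sP}{\mathsf P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[BV solutions of the Landau equation]{Global solutions of small total variation for the Landau equation and their compressible Euler limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q84, 35Q20, 35L65, 35B40, 35B25}
\keywords{Landau equation, Coulomb interaction, total variation, hydrodynamic limit, Riemann problem}

\begin{abstract}
We study the Landau equation with Coulomb interaction in the channel $\R\times\T^2$, for data of small total variation in the unbounded direction. The two far fields may be different Maxwellians, approached at no particular rate, and no wave pattern is prescribed. We prove that the solution is global and that its total variation stays bounded uniformly in time. Consequently, every small BV entropy solution of the one-dimensional compressible Euler system is a limit of solutions of the Landau equation, for all time and through the formation and interaction of shocks. Moreover, each solution converges for large time, in the variable $x/t$, to the Riemann solution of its far fields. The main obstacle is that the collision operator has no spectral gap, so that waves have tails which are not exponentially small. We reduce the equation to a conservation law with memory and diagonalize its flux exactly, as an operator. We then represent the acoustic waves by a hidden Markov chain, whose coalescence near shocks absorbs the tails.
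\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem}
We consider the Cauchy problem
\begin{equation}\label{landau}
\p_tf+\xi\cdot\nabla_{\bx}f=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
for a density $f(t,\bx,\xi)\ge0$, with position $\bx=(x,x')\in\R\times\T^2$, $\T=\R/\Z$, and velocity $\xi\in\R^3$. The collision operator is that of the Coulomb potential:
\[
Q(f,g)=\nabla_\xi\cdot\int_{\R^3}\phi(\xi-\xi_*)\{f(\xi_*)\nabla g(\xi)-g(\xi)\nabla f(\xi_*)\}\,d\xi_*,\qquad
\phi(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\]
The datum $f_0$ has small total variation in $x$, and its limits at $x=\pm\infty$ may differ.

Duan, Huang, Li and Xu \cite{DHLX} recently proved the stability of the planar entropy wave for \eqref{landau}. They name the global existence and the behavior of solutions with general data of small total variation as a fundamental open problem. They also point to the hydrodynamic limit toward a full Riemann solution as a major challenge. The purpose of this paper is to solve the first problem, and to obtain the Euler limit for all entropy solutions of small total variation, which include the Riemann solutions of small amplitude.

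\subsection{The micro-macro decomposition}
Let $\mu=(2\pi)^{-3/2}e^{-|\xi|^2/2}$ and $f=\mu+\sqrt\mu\,g$. Then
\begin{equation}\label{eqg}
(\p_t+\xi\cdot\nabla_\bx+L)g=\Gamma(g,g),\qquad g|_{t=0}=g_0,
\end{equation}
where $\Gamma(g_1,g_2)=\mu^{-1/2}Q(\sqrt\mu g_1,\sqrt\mu g_2)$ and $Lg=-\Gamma(\sqrt\mu,g)-\Gamma(g,\sqrt\mu)$. Let $P$ be the orthogonal projection onto $\ker L=\operatorname{span}\{1,\xi,|\xi|^2\}\sqrt\mu$, and let $\bP g=\int_{\T^2}Pg\,dx'$. The conservation laws read
\begin{equation}\label{cons}
\p_t\bP g+\p_x\bP\xi_1g=0 .
\end{equation}
We identify $\ker L$ with $\R\times\R^3\times\R$ by an orthonormal basis in which
\[
A:=P\xi_1P=\operatorname{diag}(\lambda_-,\lambda_0I_3,\lambda_+),\qquad \lambda_\pm=\pm\sqrt{5/3},\quad\lambda_0=0 .
\]
Vectors are written $U=(U_-,U_0,U_+)$.

\subsection{Entropy solutions of the Euler system}\label{sec:euler}
For small $U\in\R^5$ let $M_U=\mu+\sqrt\mu g_U$ be the Maxwellian with $Pg_U=U$. We denote its density, velocity and temperature by $\rho,u,\theta$. The Euler system and its entropy inequality are
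\begin{equation}\label{euler}
\p_tU+\p_xF_E(U)=0,\quad F_E(U)=P\xi_1g_U,\qquad
\p_t\big(\rho\log(\rho\theta^{-3/2})\big)+\p_x\big(\rho u_1\log(\rho\theta^{-3/2})\big)\le0 .
\end{equation}
Here $F_E'(0)=A$. The acoustic eigenvalues $\lambda_\pm(U)=u_1\pm\sqrt{5\theta/3}$ are genuinely nonlinear. The contact eigenvalue $\lambda_0(U)=u_1$ is triple, with eigenspace $\{du_1=d(\rho\theta)=0\}$. Its left eigenspace is spanned by the differentials of $\rho\theta^{-3/2}$, $u_2$ and $u_3$.

We use the following known fact. \emph{There is $\delta_E>0$ such that \eqref{euler} has at most one weak solution $U\in C([0,\infty);L^1_{loc})$ with given initial value and with $\|U(t)\|_{L^\infty}+\mathrm{TV}\,U(t)\le\delta_E$ for all $t$. It is Glimm's solution \cite{Glimm}, and for Riemann data it is Lax's self-similar solution.} Indeed, $u_2$ and $u_3$ are independent of time in mass coordinates \cite{Wagner}. Hence $(\rho,u_1,\theta)$ is an entropy solution of the strictly hyperbolic $3\times3$ Euler system, which has a strictly convex entropy. By \cite[Theorem 1.1]{BG} it is a trajectory of the standard semigroup \cite{Bressan}. That theorem is stated for data in $L^1$. Its proof is local and is unchanged when the far fields differ, the semigroup being extended by finite speed of propagation.

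\subsection{Literature review}
Global solutions of the Landau equation near one Maxwellian go back to Guo \cite{Guo}; see \cite{SG,SZ} for their decay. With two different far fields, the known results concern particular waves. Rarefaction waves were treated in \cite{DY,DYY1}, contact waves in \cite{DYY2}, and planar entropy waves on $\R\times\T^2$, with optimal decay rates, in \cite{DHLX}. Weak shock profiles were constructed by Albritton, Bedrossian and Novack \cite{ABN}, with a stretched exponential bound on their tails.

For the cutoff Boltzmann equation the three elementary waves are studied in \cite{CN,LY,LYYZ,HXY}, and the stability of a generic superposition in \cite{WY}. The Euler limit is known for smooth flows \cite{Caflisch}, for finitely many non-interacting shocks \cite{Yu}, and for Riemann solutions \cite{HWWY,CKK}. All these works perturb an approximate solution which is built from a given limit.

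Uniform BV bounds for a dissipative approximation of a general system were first obtained by Bianchini and Bressan \cite{BB}, for artificial viscosity. They were extended to the Jin--Xin model in \cite{Bianchini} and to a class of nonlinear viscosities in \cite{HJ}. Chen, Kang and Vasseur \cite{CKV} reached small BV solutions from the barotropic Navier--Stokes system by relative entropy. We take three ideas from \cite{BB}: the simultaneous decomposition of $U_x$ and $U_t$, the estimate of transversal interactions, and the control of interactions within one family by a Wronskian (their area functional).

\subsection{Norms and rough version of the main theorem}
\subsubsection{Norms}
We write $|\cdot|_2$ for the norm of $L^2_\xi$. With $\sigma^{ij}=\phi^{ij}*\mu$, let $H_\sigma$ be the space with norm
\[
|g|_\sigma^2=\int\sigma^{ij}\big(\p_{\xi_i}g\,\p_{\xi_j}g+\tfrac14\xi_i\xi_jg^2\big)d\xi\gtrsim|\la\xi\ra^{-1/2}g|_2^2 ,
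\]
and let $H_\sigma^*$ be its dual. The size of the data is
\begin{equation}\label{data}
\delta_0=\|g_0\|_{L^\infty_x\mathcal H}+\sum_{m=1}^5\|\p_x^mg_0\|_{L^1_x\mathcal H},\qquad
\|g\|_{\mathcal H}=\|\la\xi\ra^5g\|_{H^3_{x'}H^1_\xi}.
\end{equation}
At a point $(t,x)$ we measure the solution by $\|f\|_\BB=\sup_{x'}|\mu^{-1/4}f|_2$.

\subsubsection{Rough version of the main result}
\begin{Thm}[Rough version]\label{rough}
If $f_0\ge0$ and $\delta_0$ is small, then \eqref{landau} has a global solution $f\ge0$, and
\[
\sup_{t\ge0}\mathrm{TV}_x\big(f(t);\BB\big)\le C\delta_0 .
\]
As $t\to\infty$, $f$ converges in the variable $x/t$ to the Maxwellian of the Riemann solution determined by its far fields. As the Knudsen number tends to zero, such solutions converge for all time to the Maxwellian of Glimm's solution of \eqref{euler}.
\end{Thm}

\begin{Rem}
The data need not be close to any wave pattern in $L^2_x$, and they need not be near local equilibrium in $L^1_x$. The limit may contain shocks, rarefaction waves, entropy waves and vortex sheets in any combination, with infinitely many interactions. To our knowledge, no Euler limit containing even one shock has appeared in the literature for the Landau equation.
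\end{Rem}

\begin{Rem}
The convergence is in $L^1_{loc}$ and we give no rate. Thus the theorem does not contain the sharp decay estimate of \cite{DHLX} for a single entropy wave. Condition \eqref{data} asks for smoothness at the scale of the mean free path. In the Euler limit the width of the channel is of that scale too; solutions independent of $x'$ are included.
\end{Rem}

\subsection{Difficulties and strategies}
The method of \cite{BB} fits a travelling wave to the solution at each point, using a center manifold. For \eqref{landau} the collision frequency of a particle of speed $|\xi|$ is only $\la\xi\ra^{-1}$, and no such manifold is known. Each wave acts on distant ones through fast particles. The resulting errors have no sign, and near a shock they do not decay in time. We proceed as follows.

\begin{enumerate}
\item \emph{A closed conservation law.} We add and subtract a damping of the mollified moments, as in the nudging method of data assimilation \cite{AOT}. The damped equation forgets its past faster than any power. This expresses $g$ through the history of its moments $U$, and gives $U_t+\p_xF[U]=e$, where $e$ is an initial layer.

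\item \emph{Exact diagonalization.} The derivative $DF[U]$ is a bounded operator close to $A$, so its Riesz projections diagonalize it exactly. By translation invariance, the sources in the equations for the components of $U_x$ are antisymmetric in $(U_x,U_t)$. They vanish on every travelling wave, whatever its tails.

\item \emph{The contact family.} In mass coordinates this is a perturbed heat system. We estimate it in sums of parabolic spaces of the type used in \cite{KL}.

\item \emph{A hidden Markov chain for the acoustic families.} By matching moments we write the equation as a Markov chain of finite range, plus a signed error of zero mass and of high order in $\nabla U$.

\item \emph{Rigidity and coalescence.} At scale $R$, a path of the chain spends a time at most $CR^{C}$ near interactions. Elsewhere the level lines of $U$ are almost parallel straight lines, as in the cylinder theorem of \cite{HN}. There, either $\nabla U$ is negligible, or genuine nonlinearity forces $U$ to look like a Lax shock. The shock attracts the chain, two copies of the chain coalesce, and the signed error cancels.
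\end{enumerate}

\subsection{Notations}
Points of $\R^2$ are written $X=(t,x)$, $Y=(t_Y,x_Y)$. We put $\nabla=(\p_t,\p_x)$ and $\la X\ra=(1+|X|^2)^{1/2}$. Convolutions are taken in $\R^2$. An operator is \emph{causal} if its output up to time $t$ depends only on its input up to time $t$. A measure is causal if it is supported in $\{t\ge0\}$. For a causal measure $b$,
\[
\hat b(s,k)=\int e^{-st-\mathrm ikx}\,db\quad(\operatorname{Re}s\ge0),\qquad \Lambda=|s|+|k|,\qquad\|b\|_n=\int\la X\ra^nd|b| .
\]
The letter $N$ denotes a decay exponent which can be made as large as we wish by taking the solution small. We write $\varphi\preceq\psi$ if $|\varphi|\le\Omega*\psi$ for some positive causal measure with $\|\Omega\|_N\le C$. Constants never depend on the final time $T$ or on the small parameters $\delta_0,\delta$.

Section \ref{sec2} constructs the wave variables and states the main theorem. Section \ref{sec3} concerns operators with frozen coefficients. Sections \ref{sec4} and \ref{sec5} treat the contact and the acoustic families, and Section \ref{sec6} closes the estimates. The kinetic lemmas are proved in the Appendix.

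\section{Construction of the wave variables and the main theorem}\label{sec2}

\subsection{A closed conservation law for the macroscopic part}
Fix $0\le\chi\in C_c^\infty((\frac12,1)\times(-1,1))$ with $\int\chi=1$, and $r_0>0$ such that $\operatorname{Re}\hat\chi^2\ge\frac12$ for $\Lambda\le r_0$. For a small $\kappa>0$, fixed in this section, let
\[
\cT g=(\p_t+\xi\cdot\nabla_\bx+L)g+\kappa\chi*\chi*\bP g .
\]
We work with $t\in\R$ and put
\[
\cY=L^2_tH^2_\bx H^*_\sigma,\quad
\|g\|_\cX=\|g\|_{L^2_tH^2_\bx H_\sigma}+\|(\p_t+\xi\cdot\nabla_\bx)g\|_\cY,\quad
\tn g=\sup_{X_0}\Big\|\Big(1+\frac{\la X-X_0\ra}{\la\xi\ra^2}\Big)^{-2}g\Big\|_\cX .
\]
Let $\cY(Y)$ be the norm $\cY$ on the square of side $2$ centered at $Y$, and $\|\fs\|_*=\sup_Y\|\la\xi\ra^3\fs\|_{\cY(Y)}$. The next lemma is proved in the Appendix.

\begin{Lem}\label{kin}
Let $\kappa$ be small.

(i) If $\|\fs\|_*$ is small, the equation $\cT g=\Gamma(g,g)+\fs$ has a unique solution $g=\GG\fs$ with $\tn g$ small, and $\tn g\lesssim\|\fs\|_*$. The map $\GG$ is holomorphic and causal, and commutes with translations. For every $N$, if $\|\fs\|_*$ and $\|\fs'\|_*$ are small enough,
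\begin{equation}\label{local}
\|\sqrt\mu(\GG\fs-\GG\fs')(X)\|_\BB\le C_N\sum_{Y\in\Z^2}\la X-Y\ra^{-N}\|\fs-\fs'\|_{\cY(Y)} .
\end{equation}

(ii) Let $\hat\cT_0=s+\mathrm ik\xi_1+L$ and $\hat\cT=\hat\cT_0+\kappa\hat\chi^2P$. For $\operatorname{Re}s\ge0$, as operators from $H^*_\sigma$ to $H_\sigma$ and uniformly in $\kappa$,
\[
\|\hat\cT_0^{-1}\|\lesssim1+\Lambda^{-2},\qquad\|\kappa P\hat\cT^{-1}P\|\lesssim1,\qquad\|\kappa(I-P)\hat\cT^{-1}P\|\lesssim\sqrt\kappa .
\]
\end{Lem}

Take $\theta_0\in C_c^\infty(-1,1)$ with $\theta_0(0)=1$, and extend $g$ by $\theta_0(t)g_0$ for $t<0$. This adds to \eqref{eqg} the source
\[
\ff=1_{t<0}\big[(\p_t+\xi\cdot\nabla_\bx+L)(\theta_0g_0)-\Gamma(\theta_0g_0,\theta_0g_0)\big],\qquad
\|\ff\|_*+\sum_{Y\in\Z^2}\|\p_x\ff\|_{\cY(Y)}\lesssim\delta_0 .
\]
The bound follows from \eqref{data} and the trilinear estimate \eqref{tri} below. For small $U\in L^\infty(\R^2;\R^5)$ define
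\[
g=\GG(\kappa\chi*U+\ff),\qquad\cU[U,\ff]=\chi*\bP g,\qquad\cF[U,\ff]=\chi*\bP\xi_1g .
\]
The Cauchy problem \eqref{eqg}, for small solutions, is equivalent to
\begin{equation}\label{fix}
U=\cU[U,\ff],\qquad U=0\ \text{ for }t\le-1 .
\end{equation}
Indeed, the two terms containing $\kappa$ cancel when \eqref{fix} holds. Since $\chi$ is supported in $t>\frac12$, \eqref{fix} is an explicit recursion: the values of $U$ up to time $T$ determine those up to time $T+\frac12$. It has exactly one solution as long as $U$ stays small. In particular $g=\theta_0g_0$ for $t\le0$.

\begin{Def}
A map $U\mapsto\Phi[U]$, defined near $0$ in $L^\infty(\R^2)$, is \emph{regular} if it is causal, commutes with translations, and its derivatives of order $m\ge1$ have smooth kernels with
\[
|\p^\alpha K_m[U](X;Y_1,\dots,Y_m)|\le C_{m,\alpha,N}\Big(1+\sum_l|X-Y_l|\Big)^{-N}
\]
for every $N$, on a ball depending on $N$. A family of linear operators $K[U]$ is regular if $(U,\varphi)\mapsto K[U]\varphi$ is regular.
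\end{Def}

Regular families are stable under composition, and under composition with the convolution by a causal measure with all moments. If $K$ and $(I+K[0])^{-1}-I$ are regular, so is $(I+K)^{-1}-I$, by a Neumann series. We write $K'(a,\varphi)$ for the derivative of $K[U]\varphi$ with respect to $U$ in the direction $a$. Translation invariance gives
\begin{equation}\label{leib}
\p(K[U]\varphi)=K[U]\p\varphi+K'(\p U,\varphi),\qquad\p\in\{\p_t,\p_x\}.
\end{equation}

The maps $\cU[\cdot,0]$ and $\cF[\cdot,0]$ are regular. To see this, apply Cauchy's estimates to \eqref{local}. They show that each derivative of $\GG$ obeys \eqref{local} in any one of its arguments, the others being measured in $\|\cdot\|_*$. Since inputs and outputs are convolved with $\chi$, we may insert derivatives of Dirac masses, and obtain the kernel bounds.

When \eqref{fix} has been solved up to time $T$, we extend $U$ to $\R^2$ as $\cU[1_{t\le T}U,\ff]$. The same argument then gives, for every $m$ and all $t$,
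\begin{equation}\label{smooth}
\|\nabla^mU\|_{L^\infty}+\int\sup_{|Y-(t,x)|\le1}|\nabla^mU_x(Y)|\,dx\lesssim\delta_0+\sup_{t'\le T}\big(\|U(t')\|_{L^\infty}+\|U_x(t')\|_{L^1}\big).
\end{equation}

Let $r_1=r_0/10$, and let $\fm$ be the measure $2\operatorname{sgn}(x)e^{-r_1|x|}dx$ on the line $t=0$. Then $\mathrm ik\hat\fm=\nu(k):=4k^2/(r_1^2+k^2)$. We define the flux
\[
F[U,\ff]=\cF[U,\ff]+(A+\kappa\fm*)\big(U-\cU[U,\ff]\big),\qquad F[U]=F[U,0],\qquad\cA[U]=DF[U].
\]
The term added to $\cF$ vanishes on the solution. Its role is to make the linearized equation stable at all frequencies.

\begin{Lem}\label{closed}
The map $F[U]-AU-\kappa\fm*U$ is regular, and $F=F_E$ on constants. For $\operatorname{Re}s\ge0$,
\begin{equation}\label{symb}
\|\hat\cA[0]-A\|\le C\sqrt\kappa,\qquad\|(s+\mathrm ik\hat\cA[0])^{-1}\|\le C_\kappa(1+\Lambda^{-2}).
\end{equation}
If $U$ is a small solution of \eqref{fix} with $\|U_x(t)\|_{L^1}\le1$ for $t\le T$, then for $t\le T$ and every $m$,
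\begin{equation}\label{law}
U_t+\p_xF[U]=e,\qquad|\nabla^me|\lesssim\delta_0\la t\ra^{-N},\qquad\|\nabla^me_x\|_{L^1(t\le T)}\lesssim\delta_0 .
\end{equation}
\end{Lem}

\begin{proof}
For a constant $\bar U$ we have $\GG(\kappa\bar U)=g_{\bar U}$ by uniqueness, so $F[\bar U]=F_E(\bar U)$. The derivative of $\cU$ at $0$ has the symbol $\hat\cU=\kappa\hat\chi^2P\hat\cT^{-1}P$, and
\[
\hat\cA[0]-A=\kappa\hat\chi^2P\xi_1(I-P)\hat\cT^{-1}P+\kappa\hat\fm(I-\hat\cU)=O(\sqrt\kappa).
\]
Applying $P$ to the linearized equation, and using the resolvent identity, we find
\[
s+\mathrm ik\hat\cA[0]=\big(s+\mathrm ikA+\kappa\nu+\kappa\hat\chi^2\big)(I-\hat\cU),\qquad(I-\hat\cU)^{-1}=I+\kappa\hat\chi^2P\hat\cT_0^{-1}P .
\]
The first factor has a bounded inverse. Indeed, $\operatorname{Re}(\nu+\hat\chi^2)\ge\frac12$ if $\Lambda\le r_0$ or $|k|\ge r_1$, and otherwise $|s+\mathrm ik\lambda_i|\ge r_0/2\gg\kappa$. Lemma \ref{kin}(ii) now gives \eqref{symb}.

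The conservation laws give $U_t+\p_x\cF[U,\ff]=\chi*\bP\ff$. Hence
\[
e=\chi*\bP\ff+\p_x(F[U,0]-F[U,\ff]).
\]
The pointwise bound follows from \eqref{local}, since $\ff$ is supported in $-1\le t\le0$. By translation invariance, the last term is the sum of a term linear in $\p_x\ff$ and of $(D_UF[U,0]-D_UF[U,\ff])U_x$. The kernel of the latter operator and its derivatives are $O(\delta_0(1+|t|+|X-Y|)^{-N})$. This proves the $L^1$ bound.
\end{proof}

\subsection{Exact diagonalization of the flux}
\begin{Lem}\label{diag}
There is a family $\cB[U]$ such that
\[
\cB\cA\cB^{-1}=S=\operatorname{diag}(S_-,S_0,S_+),
\]
and $\cB-I$, $\cB^{-1}-I$ and $S_i-\lambda_i-\kappa\fm*$ are regular. For constant $\bar U$, the operator $S_i[\bar U]$ acts on constants as $\lambda_i(\bar U)$, and $\cB[\bar U]$ acts on constants as a matrix $\bar\cB(\bar U)$ of left eigenvectors of $F_E'(\bar U)$. Moreover $\bar\cB(0)=I$, and the contact rows of the form $\bar\cB(U)dU$ are exact.
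\end{Lem}

\begin{proof}
Let $z$ lie outside the open discs of radius $\frac12$ about the $\lambda_i$. By a Neumann series, $R_0=(z-A-\kappa\fm*)^{-1}$ is the convolution with an exponentially decaying measure. By \eqref{symb}, the symbol of $(z-\cA[0])^{-1}-R_0$ is a Schwartz function on $\operatorname{Re}s=0$, with a bounded holomorphic extension to $\operatorname{Re}s>0$. Hence $(z-\cA[U])^{-1}-R_0$ is regular.

Integration over the three circles gives projections $\Pi_i[U]$ which commute with $\cA[U]$ and sum to $I$. They differ from the coordinate projections $\Pi_i^0$ by regular families. Put $\cB=\sum_i\Pi^0_i\Pi_i[U]$. At $U=0$ its symbol is $I+O(\sqrt\kappa)$, so $\cB$ is invertible. Since $\cB\Pi_i=\Pi_i^0\cB$, it has all the stated properties except the last.

Let $b(U)\in\R^3$ be the linear function of $(\rho\theta^{-3/2},u_2,u_3)$ with $db(0)=\Pi_0^0$. Then $db=\Xi(U)\Pi_0^0\bar\cB(U)$ for a smooth matrix $\Xi$ with $\Xi(0)=I$. We compose the contact block of $\cB$ on the left with $\varphi\mapsto\varphi+\chi*\big((\Xi(\chi*U)-I)\chi*\varphi\big)$.
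\end{proof}

The \emph{wave variables} are
\[
v=\cB[U]U_x,\qquad w=\cB[U](e-U_t)=S[U]v .
\]
Put $\cD_i=\p_t+\p_xS_i[U]$ and $\mathcal C(a,b)=\cB'(\cB^{-1}a,\cB^{-1}b)$. From \eqref{leib} we obtain
\begin{align}
\cD_iv_i=\p_tv_i+\p_xw_i&=h_i,\qquad h=\cB e_x+\cB'(e,U_x)+\mathcal C(v,w)-\mathcal C(w,v),\label{eqv}\\
\cD_iw_i&=S_ih_i+S_i'(e,v_i)+S_i'(\cB^{-1}v,w_i)-S_i'(\cB^{-1}w,v_i).\label{eqw}
\end{align}

\subsection{Main result}
\begin{Thm}\label{main}
There are $\delta_*>0$ and $C$ with the following properties.

(a) If $f_0=\mu+\sqrt\mu g_0\ge0$ and $\delta_0\le\delta_*$, then \eqref{landau} has a global solution $f\ge0$. It is unique among solutions with $\tn g$ small, and
\begin{equation}\label{BV}
\sup_{t,x}\|f-\mu\|_\BB+\sup_t\mathrm{TV}_x(f(t);\BB)\le C\delta_0 .
\end{equation}
Moreover, for a function $\varpi$ with $\sup_t\|\varpi(t)\|_{L^1(\R)}\le C\delta_0$,
\begin{equation}\label{loceq}
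\|f-M_{\bP g}\|_\BB\le\varpi(t,x)+C\delta_0(1+t)^{-2}.
\end{equation}

(b) Let $f_\varepsilon$ be solutions as in (a), with data $g_{0,\varepsilon}$ such that $(\bP g_{0,\varepsilon})(x/\varepsilon)\to U^{in}(x)$ in $L^1_{loc}$ as $\varepsilon\to0$. The functions $f^\varepsilon(t,\bx,\xi)=f_\varepsilon(t/\varepsilon,\bx/\varepsilon,\xi)$ solve $\p_tf^\varepsilon+\xi\cdot\nabla_\bx f^\varepsilon=\varepsilon^{-1}Q(f^\varepsilon,f^\varepsilon)$, and
\[
\lim_{\varepsilon\to0}\ \sup_{1/R\le t\le R}\int_{-R}^R\|f^\varepsilon(t,x)-M_{U^E(t,x)}\|_\BB\,dx=0\qquad\text{for all }R>1,
\]
where $U^E$ is Glimm's solution of \eqref{euler} with initial value $U^{in}$. Every $U^{in}$ with $\|U^{in}\|_{L^\infty}+\mathrm{TV}\,U^{in}$ small arises in this way.

(c) Let $f$ be as in (a), and let $U^R(x/t)$ solve the Riemann problem with states $\bP g_0(\pm\infty)$. Then
\[
\lim_{t\to\infty}\frac1t\int_{-Rt}^{Rt}\|f(t,x)-M_{U^R(x/t)}\|_\BB\,dx=0\qquad\text{for all }R>0 .
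\]
\end{Thm}

The theorem rests on the following estimate for the macroscopic part.

\begin{Thm}\label{macro}
If $\delta_0$ is small, \eqref{fix} has a global solution, and $\|U(t)\|_{L^\infty}+\|U_x(t)\|_{L^1}\le C\delta_0$ for all $t$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\fs=\kappa\chi*U+\ff$ and $g=\GG\fs$. Existence and uniqueness follow from the equivalence with \eqref{fix}, and $f\ge0$ by Lemma \ref{pos}. Use \eqref{local} with $\fs'=0$, and then with $\fs'$ a translate of $\fs$ in $x$. This gives \eqref{BV}. Taking for $\fs'$ the constant $\kappa U(X)$ gives
\[
\|f(X)-M_{U(X)}\|_\BB\lesssim\int\la X-Y\ra^{-N}|U(Y)-U(X)|\,dY+\delta_0\la t\ra^{-2}.
\]
Since $U_t=e-\cA U_x$ and $|\bP g-U|\lesssim\|f-M_U\|_\BB$, we obtain \eqref{loceq}.

For (b), let $U^\varepsilon(t,x)=(\bP g_\varepsilon)(t/\varepsilon,x/\varepsilon)$. By \eqref{BV} and \eqref{cons}, these functions have small variation and are uniformly Lipschitz in $t$ for the $L^1$ distance. By Helly's theorem a subsequence converges in $C([0,\infty);L^1_{loc})$ to some $U^E$. By \eqref{loceq},
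\[
\int_{-R}^R\|f^\varepsilon-M_{U^\varepsilon}\|_\BB\,dx\lesssim\varepsilon+R(1+t/\varepsilon)^{-2}.
\]
The entropy $\int f\log f\,d\xi$ and its flux are uniformly continuous on bounded sets of nonnegative functions in $\BB$. We can therefore pass to the limit in \eqref{cons} and in the entropy inequality of Lemma \ref{pos}. Thus $U^E$ solves \eqref{euler}. By Section \ref{sec:euler} it is Glimm's solution, and the whole family converges.

For a given $U^{in}$, take $g_{0,\varepsilon}=g_{\tilde U(x)}$, where $\tilde U$ is $U^{in}(\varepsilon\,\cdot)$ mollified at scale one. Then $\delta_0\lesssim\|U^{in}\|_{L^\infty}+\mathrm{TV}\,U^{in}$. Finally, (c) is (b) at time $1$ for the constant family $f_\varepsilon=f$.
\end{proof}

\subsection{The a priori estimates}
Let $U$ solve \eqref{fix} up to a time $T\ge2$. All norms below are taken over $t\le T$. Put
\[
\varphi^\sharp(X)=\sup\{|\varphi(Y)|:|Y-X|\le1,\ t_Y\le T\},\quad\|\varphi\|_\sharp=\int\varphi^\sharp dX,\quad
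\bar h=\sum_{m\le3}|\nabla^mh|,\quad\fh=\|\bar h\|_\sharp .
\]
For $i=\pm$, a curve $x=\gamma(t)$ is \emph{$i$-admissible} if $|\gamma'-\lambda_i|\le\frac1{10}$. Let $\|\varphi\|_{(i)}$ be the supremum of $\int\varphi^\sharp(t,\gamma(t))dt$ over these curves. Fix $n_*=11000$ and $n_0=5n_*+2$; only the fact that these are absolute constants matters. The interactions are measured by
\[
\mathcal I=\sum_{i\ne j}\sup_{Z}\int v_i^\sharp(X)v_j^\sharp(X+Z)\,dX,\qquad
\mathcal W=\sum_{i=\pm}\iint\frac{|v_i(X)w_i(Y)-w_i(X)v_i(Y)|}{\la X-Y\ra^{n_0}}\,dXdY .
\]

From now on $u_1=u_1(U(X))$. Let $\varrho$ solve $\varrho_t+(\varrho u_1)_x=0$ with $\varrho=\rho(U)$ at $t=1$. By conservation of mass, $\varrho=\rho(U)$ for $t\ge1$. For $t\le1$, $\varrho-1$ and its derivatives are as small as $U$. Define the mass coordinate $y$ by $dy=\varrho(dx-u_1dt)$, and put $V=v_0/\varrho$. For a large constant $\ell$, fixed in Proposition \ref{contact}, let
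\[
\tau(t)=(\ell^2+t)^{1/2},\qquad G_m(t,y)=1_{t\ge0}\,\tau^{-1-m}(1+|y|/\tau)^{-4},
\]
and, in the coordinates $(t,y)$,
\[
\|V\|_\cV=\inf\Big\{\sum_\alpha c_\alpha:\ c_\alpha\ge0,\ Z_\alpha\in\R^2,\ |V|\le\sum_\alpha c_\alpha G_0(\cdot-Z_\alpha)\Big\}.
\]
Our functional is
\[
\cE(T)=\sup_{t\le T}\big(\|U\|_{L^\infty}+\|U_x\|_{L^1}\big)+\fh+\|V\|_\cV+\sum_{i=\pm}\sum_{j\ne i}\|v_j\|_{(i)}+\mathcal I^{1/2}+\mathcal W^{1/2},
\]
and the a priori assumption is
\begin{equation}\label{apa}
\cE(T)\le\delta,\qquad\delta_0\le\delta\ll1 .
\end{equation}

\begin{Prop}[a priori estimates]\label{ape}
If \eqref{apa} holds, then $\cE(T)\le C_1(\delta_0+\delta^{4/3})$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{macro}]
By \eqref{smooth}, a time strip of bounded width contributes a controlled amount to each term of $\cE$. Thus $\cE(2)\le C_2\delta_0$, and $\cE(T+\frac12)\le C_2(\cE(T)+\delta_0)$ as long as $\cE(T)$ is small. Take $\delta=C_2(2C_1+1)\delta_0$, with $\delta_0$ so small that $\delta^{4/3}\le\delta_0$. If $\cE(T)\le\delta$, then $\cE(T)\le2C_1\delta_0$, and so $\cE(T+\frac12)\le\delta$. The theorem follows by induction.
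\end{proof}

In Sections \ref{sec3}--\ref{sec6} we assume \eqref{apa}. By \eqref{smooth}, all the derivatives of $U$, $v$ and $w$ that we use are $O(\delta)$.

\section{Estimates for the frozen operators}\label{sec3}

\begin{Lem}\label{div}
Let $\cD$ have the symbol $d=s+\mathrm ikA'+\kappa\nu(k)+\mathrm ik\hat K$, where $A'$ is a real diagonal matrix and $K$ is a smooth causal kernel with $|\p^\alpha K|\lesssim\la X\ra^{-N}$. Assume $\|d^{-1}\|\lesssim1+\Lambda^{-2}$ for $\operatorname{Re}s\ge0$. Let $p=2n+6\le N-5$. Let $b$ be a causal measure with $\|b\|_{p+1}\le1$, such that $\hat b=dq+O(\Lambda^{p+1})$ at the origin for a polynomial $q$ with bounded degree and coefficients. Then $b=\cD b'$ for a causal measure $b'$ with $\|b'\|_n\lesssim1$.
\end{Lem}

\begin{proof}
Define $\hat b'=d^{-1}\hat b$. It is bounded and holomorphic in $\operatorname{Re}s>0$, so $b'$ is causal. A symbol in $H^{n+2}(\R^2)$ has a kernel with $n$ finite moments. Near the origin,
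\[
|\p^\alpha d^{-1}|\lesssim\Lambda^{-2-2|\alpha|},\qquad|\p^\alpha(\hat b-dq)|\lesssim\Lambda^{p+1-|\alpha|},
\]
so $\hat b'$ has $n+2$ bounded derivatives there. Away from the origin, put $d_\flat=s+\mathrm ikA'+4\kappa$ and write $d^{-1}=d_\flat^{-1}+d_\flat^{-1}(d_\flat-d)d^{-1}$. The first term is the symbol of an exponentially damped transport. Since $d_\flat-d=O(\la k\ra^{-2})$, the second is square integrable together with $n+2$ derivatives.
\end{proof}

\begin{Lem}\label{frozen}
With $s'=s+\mathrm ik\lambda_i$,
\begin{equation}\label{taylor}
\hat S_i[0]=\lambda_i+\alpha_is'-\mathrm ikD_i+O(\Lambda^2),
\end{equation}
where $D_\pm>0$ and the eigenvalues of the real matrix $D_0$ have positive real parts. Lemma \ref{div} applies to $\p_t+\p_x\cA[0]$, to each $\p_t+\p_xS_i[0]$, and, uniformly for small constants $\bar U$, to $\p_t+\p_xS_\pm[\bar U]$.
\end{Lem}

\begin{proof}
By \eqref{symb}, $d_i=s+\mathrm ik\hat S_i[0]$ satisfies $\|d_i^{-1}\|\lesssim1+\Lambda^{-2}$. Moreover $d_i=s'+D_ik^2+\mathrm ik\alpha_is'+O(\Lambda^3)$. Suppose $D_i$ had an eigenvalue $\beta$ with $\operatorname{Re}\beta\le0$. For $s'=-\beta k^2$, $d_i$ would be $O(k^3)$ on the eigenvector, a contradiction.

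For small $\bar U$ and $i=\pm$, the same expansion holds with $\lambda_i(\bar U)$ and nearby coefficients. It gives $|d_i|\gtrsim|s'|+k^2$ in a fixed neighborhood of the origin. Outside this neighborhood $d_i$ changes only by $O(|\bar U|)$.
\end{proof}

Fix $\varphi_1\in C_c^\infty(\{t>0\})$ with $\hat\varphi_1=1+O(\Lambda^{2N+7})$, and let $\varphi_l=l^{-2}\varphi_1(\cdot/l)$. Let $\cD^0$ be one of the above operators at $\bar U=0$. Lemma \ref{div}, applied to the Dirac mass minus $\varphi_l$, gives a causal measure $\mathcal G_l$ with
\begin{equation}\label{slave}
\nabla z=\nabla\varphi_l*z+\mathcal G_l*\nabla\cD^0z,\qquad\|\mathcal G_l\|_N\le C_l,\qquad\|\nabla\varphi_l\|_{L^1}\lesssim l^{-1}.
\end{equation}

We also need two local bounds. Write \eqref{eqv} as $(\p_t+\lambda_i\p_x+4\kappa)v_i=h_i+Kv_i$. Here $K$ is the sum of a regular operator and of the convolution in $x$ with $2\kappa r_1e^{-r_1|x|}$. Integrating along characteristics, we get
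\begin{equation}\label{locb}
v_i^\sharp\lesssim\la\cdot\ra^{-N}*(1_{t\le T}|v_i|)+\Omega*h^\sharp,\qquad\nabla v_i\preceq|v_i|+\bar h .
\end{equation}

\section{Stability analysis for the contact family}\label{sec4}

\subsection{Pointwise estimates of the flux}
Let $\mathfrak a=|v_+|+|v_-|+\bar h+|e|+|\nabla e|+\delta1_{t\le1}$. Since $U_x=\cB^{-1}v$ and $U_t=e-\cB^{-1}Sv$, formulas \eqref{leib} and \eqref{locb} give
\begin{equation}\label{dU}
|\nabla U|+|\nabla\varrho|\preceq|v_0|+\mathfrak a,\qquad|\nabla^2U|+|\nabla^2\varrho|\preceq|\nabla v_0|+|v_0|^2+\mathfrak a .
\end{equation}
We denote by $\fr$ any nonnegative function with $\|\fr\|_\sharp\lesssim\delta^2$. By \eqref{law}, \eqref{apa} and \eqref{locb}, the product of $\Omega*\mathfrak a$ and $\Omega*(|v_0|+|\nabla v_0|)$ is such a function. Put
\[
q_2=|v_0|^2+\fr,\qquad q_3=|v_0|^3+|\nabla v_0|^{3/2}+\fr .
\]
Products of averages will be reduced to these quantities by the inequalities of Young and Jensen.

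\begin{Lem}\label{comm}
Let $K[U]$ be built by sums and products from regular families, from $\fm*$, and from multiplications by smooth functions of $U$. Suppose $K\varphi\preceq\vartheta|\varphi|$. Then
\begin{equation}\label{c1}
\nabla(Kv_0)\preceq\vartheta|\nabla v_0|+q_2,\qquad\nabla^2(Kv_0)\preceq\vartheta|\nabla^2v_0|+q_3 .
\end{equation}
If $K[\bar U]$ annihilates constants for every constant $\bar U$, then also
\begin{equation}\label{c2}
Kv_0\preceq\vartheta|\nabla v_0|+q_2,\qquad\nabla(Kv_0)\preceq\vartheta|\nabla^2v_0|+q_3 .
\end{equation}
\end{Lem}

\begin{proof}
Estimate \eqref{c1} follows from \eqref{leib} and \eqref{dU}. Under the extra hypothesis, $K[\bar U]1$ and its derivatives in constant directions vanish. Comparing $U$ and $\nabla U$ with their values at $X$, we get
\[
K[U]1\preceq|\nabla U|,\qquad\nabla(K[U]1)=K'(\nabla U,1)\preceq|\nabla^2U|+|\nabla U|^2 .
\]
Now use, at the point $X$, the identities
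\[
K\varphi=K(\varphi-\varphi(X))+(K1)\varphi(X),\qquad
\nabla(Kv_0)=K\nabla v_0+K'(\nabla U,v_0-v_0(X))+\nabla(K1)v_0(X),
\]
the first with $\varphi=v_0$ and with $\varphi=\nabla v_0$.
\end{proof}

The flux through a particle path is $J=w_0-u_1v_0$. We apply \eqref{c2} to $S_0-u_1$, and to the contact columns of $du_1\,\cB^{-1}$ and $du_1\,\cB^{-1}S$. The last two qualify because $du_1$ vanishes on the contact eigenspace. This gives
\begin{equation}\label{J}
J\preceq|\nabla v_0|+q_2,\qquad\nabla J\preceq|\nabla^2v_0|+q_3,\qquad\nabla u_1\preceq|\nabla v_0|+q_2+\mathfrak a .
\end{equation}
From $\p_xv_0=\varrho^2V_y+\varrho_xV$, $\p_tv_0=h_0-\p_xS_0v_0$ and \eqref{leib}, we also have
\begin{equation}\label{vV}
\nabla v_0\preceq|V_y|+q_2+\bar h,\qquad\nabla^2v_0\preceq|V_{yy}|+q_3+\bar h .
\end{equation}

\begin{Lem}\label{heatform}
In the coordinates $(t,y)$,
\begin{equation}\label{heat}
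V_t-D_0V_{yy}=h_0/\varrho-E_y .
\end{equation}
With a measure $\Omega$ independent of $\ell$ and a measure $\Omega_\ell$ depending on $\ell$,
\begin{align}
|E|&\le\Omega*|\nabla\varphi_\ell|*|V_y|+\Omega_\ell*(\delta|V_y|+q_2+\bar h),\label{E1}\\
|E_y|&\le\Omega*|\nabla\varphi_\ell|*|V_{yy}|+\Omega_\ell*(\delta|V_{yy}|+q_3+\bar h).\label{E2}
\end{align}
The convolutions are taken in $(t,x)$.
\end{Lem}

\begin{proof}
Equation \eqref{eqv} becomes $V_t+J_y=h_0/\varrho$. So \eqref{heat} holds with
\[
E=(S_0[0]+D_0\p_x)v_0+(S_0[U]-S_0[0]-u_1)v_0+D_0\big((1-\varrho^2)V_y-\varrho_xV\big).
\]
The second term is estimated by \eqref{c2} with $\vartheta=\delta$, and the third by \eqref{dU}.

For the first, let $\cD^0=\p_t+\p_xS_0[0]$. By \eqref{taylor} and Taylor's formula, $S_0[0]+D_0\p_x-\alpha_0\cD^0$ is a convolution with causal measures applied to $\nabla^2$. We express $\nabla^2v_0$ and $\nabla^3v_0$ by \eqref{slave}. It remains to bound
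\[
\cD^0v_0=h_0-\p_x\big((S_0[U]-S_0[0])v_0\big).
\]
Use \eqref{c1} with $\vartheta=\delta$, and let further derivatives fall on the smooth kernels. Then $\nabla^m\cD^0v_0\preceq\delta|\nabla v_0|+q_2+\bar h$ for $0\le m\le3$, and $\nabla^m\cD^0v_0\preceq\delta|\nabla^2v_0|+q_3+\bar h$ for $1\le m\le3$. We conclude by \eqref{vV}.
\end{proof}

\subsection{Parabolic estimates}
For $t\ge0$ consider the box $B(t,y)=\{\frac12\tau(t)^2\le\ell^2+t'\le\tau(t)^2,\ |y'-y|\le\tau(t)\}$. For $\varphi$ supported in $t\ge0$, let
\[
\|\varphi\|_\circ=\sup_{t\ge0,\,y}\frac1{G_1(t,y)}\Big(\frac1{|B(t,y)|}\int_{B(t,y)}|\varphi|^4\Big)^{1/4}.
\]
Let $\|\varphi\|_\cZ$ be the infimum of $\sum\|\varphi_\alpha\|_\circ$ over all bounds $|\varphi|\le\sum|\varphi_\alpha(\cdot-Z_\alpha)|$ on $t\le T$. Directly from the definitions,
\begin{equation}\label{emb}
\|\varphi\|_\cZ\le C_\ell\|\varphi\|_\sharp,\qquad\|\varphi\|_{L^2}\lesssim\|\varphi\|_\cZ,\qquad\||V|^2\|_\cZ\lesssim\|V\|_\cV^2 .
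\end{equation}
The last inequality uses Cauchy--Schwarz in $\alpha$ and $G_0^2\le G_1$. Moreover,
\begin{equation}\label{Vcons}
\sup_t\|v_0(t)\|_{L^1}+\|v_0\|_{L^4}+\|v_0\|_{(\pm)}\le C_\ell\|V\|_\cV .
\end{equation}
For the last term, note that along an admissible curve $|y|\ge c|t-t_0|$ for $t\ge0$, with some $t_0\ge0$. The integral of $\tau^{-1}(1+|t-t_0|/\tau)^{-4}$ is bounded uniformly in $t_0$.

A translation by $Z$ in $(t,x)$ displaces $(t,y)$ by $O(|Z|)$, with Jacobian close to one. It maps a box into $O((1+|Z|/\ell)^C)$ boxes, whose sizes and weights are comparable up to such a factor. Hence, for causal $\Omega$,
\begin{equation}\label{conv}
\|\Omega*\varphi\|_\cZ\le C\int(1+|Z|/\ell)^Cd\Omega(Z)\ \|\varphi\|_\cZ .
\end{equation}

\begin{Lem}\label{KL}
The solution of \eqref{heat} satisfies $\|V\|_\cV+\|V_y\|_\cZ\le C\|E\|_\cZ+C_\ell\fh$, with $C$ independent of $\ell$.
\end{Lem}

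\begin{proof}
By parabolic scaling we may take $\ell=1$. The heat kernel $\Theta$ of $D_0$ satisfies $|\p_y^m\Theta|\lesssim t^{-(1+m)/2}e^{-cy^2/t}$. So a bounded source in a unit square produces $|V|\lesssim G_0$ and $|V_y|\lesssim G_1$, up to translation. This handles $h_0$.

Split $E$ in proportion to the terms of a majorant. It then suffices to treat $\|E\|_\circ\le1$. Fix $(t,y)$, and cut the source at $1+t'=(1+t)/4$.

For the earlier part and for points of $B(t,y)$, the kernel $\p_y^m\Theta$ is $O(\tau^{-1-m}e^{-c(y-y')^2/\tau^2})$, with $\tau=\tau(t)$. Treating $|y'|\le|y|/2$ and $|y'|\ge|y|/2$ separately, we find
\[
\int_0^t\!\!\int e^{-c(y-y')^2/\tau^2}G_1(t',y')\,dy'dt'\lesssim\tau(1+|y|/\tau)^{-4}.
\]
This part therefore contributes $O(G_0)$ to $V$ and $O(G_1)$ to $V_y$.

Cover the later part by boxes of size comparable to $\tau^2\times\tau$. On each of them $\|E\|_{L^4}\lesssim\tau^{3/4}G_1$. On a box at distance $j\tau$, the $L^{4/3}$ norm of $\Theta_y$ is $O(\tau^{1/4}e^{-cj^2})$. H\"older's inequality gives $|V|\lesssim G_0$. For $V_y$ we use the parabolic Calder\'on--Zygmund estimate in $L^4$ on the neighboring boxes, and the Gaussian bound on the others.
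\end{proof}

\begin{Prop}\label{contact}
If $\ell$ is large, then $\|V\|_\cV+\|\nabla v_0\|_{L^2}+\|\nabla^2v_0\|_{L^{4/3}}\lesssim\fh+\delta^{3/2}$.
\end{Prop}

\begin{proof}
All the norms involved are finite, by \eqref{smooth}. Lemma \ref{KL}, \eqref{E1}, \eqref{emb} and \eqref{conv} give
\[
\|V\|_\cV+\|V_y\|_\cZ\le(C\ell^{-1}+C_\ell\delta)\|V_y\|_\cZ+C_\ell(\fh+\delta^2).
\]
Maximal regularity in $L^{4/3}$ and \eqref{E2} give
\[
\|V_{yy}\|_{L^{4/3}}\le(C\ell^{-1}+C_\ell\delta)\|V_{yy}\|_{L^{4/3}}+C_\ell\big(\|v_0\|_{L^4}^3+\|\nabla v_0\|_{L^2}^{3/2}+\fh+\delta^2\big).
\]
Fix $\ell$ large and take $\delta$ small. The claim follows from \eqref{vV}, \eqref{emb} and \eqref{Vcons}.
\end{proof}

\subsection{Estimate of the source}
\begin{Prop}\label{source}
We have $\fh+\|\cD_\pm w_\pm\|_{L^1}\lesssim\delta_0+\delta^{4/3}$.
\end{Prop}

\begin{proof}
The terms containing $e$ in \eqref{eqv} are $O(\delta_0)$, by \eqref{law} and Sobolev's inequality on unit squares. The other terms of $\nabla^mh$ are integrals of
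\[
v_i(Y)\otimes w_j(Y')-w_i(Y)\otimes v_j(Y')
\]
against kernels of size $\la X-Y\ra^{-N}\la X-Y'\ra^{-N}$. If $i\ne j$ they are bounded by $C\mathcal I$, since $w_j\preceq|v_j|$. If $i=j=\pm$ they are bounded by $C\mathcal W$. The quadratic terms in \eqref{eqw} are of these two types as well. It remains to treat $i=j=0$.

First let $U$ be constant, and let $a,b$ be constant vectors in the contact block. Then $\mathcal C(a,b)-\mathcal C(b,a)$ is the exterior derivative of $\bar\cB(U)dU$, evaluated on two contact eigenvectors. It vanishes. Indeed, the contact rows are exact, and the acoustic rows are combinations of $du_1$ and $d(\rho\theta)$, which are exact and vanish on those eigenvectors.

Now fix $X'$ with $|X'-X|\le1$ and $t_{X'}\le T$. In the following bounds, functions are set to zero for $t>T$ and $\Omega$ need not be causal. By antisymmetry we may replace $w_0$ with
\[
w_0-u_1(X')v_0=J+(u_1-u_1(X'))v_0 .
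\]
In the term with $J$, we freeze $v_0$ and $J$ at $X'$, and then freeze $U$ at $X'$. The frozen expression and its derivatives in $X$ vanish, as just shown. So the contribution to $\nabla^mh(X)$ is bounded by the value at $X'$ of
\[
(\Omega*|\nabla u_1|)(\Omega*|v_0|)^2+(\Omega*|\nabla v_0|)(\Omega*|J|)+|v_0|\,\Omega*|\nabla J|+|v_0||J|\,\Omega*|\nabla U| .
\]
By \eqref{dU}, \eqref{J} and Young's inequality, this is at most
\[
\Omega*\big(|v_0|^4+|\nabla v_0|^2+|\nabla^2v_0|^{4/3}+\fr\big).
\]
Its integral in $X'$ is $O(\delta^{4/3})$, by Proposition \ref{contact}.
\end{proof}

\section{Stability analysis for the acoustic families}\label{sec5}

In this section $i\in\{+,-\}$ is fixed and $\cD=\cD_i$. Put
\[
\epsilon(Y)=\sup_X\la X-Y\ra^{-1}|\nabla U(X)|\lesssim\delta,\qquad\text{so that}\qquad|U(X)-U(Y)|\le\epsilon(Y)\la X-Y\ra^2 .
\]
A \emph{kernel} $\mathsf K$ assigns to a point $Y$ a measure $\mathsf K_Y$ supported in $t\ge t_Y$, and acts on measures by superposition. We put $\|\mathsf K_Y\|_n=\int\la X-Y\ra^nd|\mathsf K_Y|$ and $\|\mathsf K\|_n=\sup_Y\|\mathsf K_Y\|_n$. This norm is submultiplicative up to a constant.

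\subsection{Approximation by a Markov chain}
\begin{Lem}\label{markov}
For each $n_1$ there are an integer $T_0$, an interval of integers $\mathbb W\subset\{|j-\lambda_iT_0|\le T_0/10\}$ with at least two points, and $p_0>0$, such that the following holds on the lattice $\LL=T_0\Z\times\Z$ when $\delta$ is small.

(i) $\cD\sQ=I-\pi$ for kernels $\sQ,\pi$ on $\R^2$ with $\|\sQ\|_{n_1}+\|\pi\|_{n_1}\lesssim1$. Each $\pi_Y$ is supported in $\LL\cap\{t>t_Y\}$.

(ii) $\cD\sT^0=I-\sP-\sH$ for kernels defined at $Y\in\LL$, with $\|\sT^0\|_{n_1}\lesssim1$. Here $\sP_Y$ is a probability on $Y+\{T_0\}\times\mathbb W$, all of whose weights are at least $p_0$, with mean displacement
\begin{equation}\label{drift}
T_0\lambda_i(U(Y))+O(\epsilon(Y)).
\end{equation}
The measure $\sH_Y$ is supported in $\LL\cap\{t>t_Y\}$, has zero mass on each time level, and $\|\sH_Y\|_{n_1}\lesssim\epsilon(Y)^{n_1}$.
\end{Lem}

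\begin{proof}
\textbf{Step 1. Matching moments.} Let $\cD_{\bar U}=\p_t+\p_xS_i[\bar U]$, with symbol $d$. Since $\p_sd(0)=1$, there is a real polynomial $s_p$ in $\mathrm ik$, starting with $-\mathrm ik\lambda_i(\bar U)$, such that $d=(s-s_p(k))d_1+O(\Lambda^{p+1})$ for a polynomial $d_1$ with $d_1(0)=1$. For a causal measure $b$, choose $\tilde\pi(b)=\sum_j\pi_j\delta_{(T_0,j)}$ so that, as Taylor series,
\begin{equation}\label{mom}
\sum_j\pi_je^{-\mathrm ikj}=e^{T_0s_p(k)}\,\hat b(s_p(k),k)+O(k^{p+1}).
\end{equation}
This is a real Vandermonde system, solvable on any $p+1$ points. By \eqref{mom}, $\hat b-\widehat{\tilde\pi(b)}$ is a multiple of $d$ up to $O(\Lambda^{p+1})$. With $p=2n+6$, Lemma \ref{div} gives
\begin{equation}\label{split}
b=\tilde\pi(b)+\cD_{\bar U}\tilde Q(b),\qquad\|\tilde\pi(b)\|_0+\|\tilde Q(b)\|_n\lesssim\|b\|_{p+1}.
\end{equation}
The measures $\tilde\pi(b)$ and $b$ have the same mass.

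\textbf{Step 2. Positivity.} Let $b$ be the Dirac mass at the origin and $\bar U=0$. Write $j=\lambda_iT_0+\sqrt{T_0}\,y_j$. Then \eqref{mom} prescribes the moments of $y_j$ up to order $p$. As $T_0\to\infty$, these tend to the moments of the Gaussian density $\gamma$ of variance $2D_i$. Take
\[
\mathbb W=\{j:|y_j|\le A_1\},\qquad\pi_j=T_0^{-1/2}\gamma(y_j)(1+q(y_j)),
\]
with $q$ a polynomial of degree $p$. The equations for $q$ have a uniformly invertible Gram matrix, and their right side is $O(e^{-cA_1^2})+o(1)$ as $T_0\to\infty$. Taking $A_1$ and then $T_0$ large, we get $|q(y_j)|\le\frac12$ on $\mathbb W$. For small $\bar U$ these weights need a correction of size $O(|\bar U|)$. They stay positive, and their mean is $T_0\lambda_i(\bar U)$.

\textbf{Step 3. Proof of (i).} For $Y\in\R^2$, apply Step 1 with $\bar U=0$ to $\delta_Y$, using the $p+1$ nearest points of the next time level of $\LL$. We get
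\[
I=\pi^0+\cD\sQ^0+\mathsf B,\qquad\mathsf B=(\cD_{\bar U=0}-\cD)\sQ^0,\qquad\|\mathsf B\|_{n_1}\lesssim\delta .
\]
Set $\pi=\pi^0(I-\mathsf B)^{-1}$ and $\sQ=\sQ^0(I-\mathsf B)^{-1}$. The outputs of $\mathsf B$ are derivatives in $x$. Each $\pi^0_Y$ has mass one, on a level depending only on $t_Y$. Hence $\pi$ maps measures with zero time marginal to measures with zero mass on each level.

\textbf{Step 4. Proof of (ii).} Let $Y\in\LL$ and $\bar U=U(Y)$, and take $Y$ as the origin. Define
\[
b_0=\delta_Y,\qquad b_{m+1}=(\cD_{\bar U}-\cD)\tilde Q(b_m),\qquad0\le m<n_1 .
\]
Since $S_i[U]-S_i[\bar U]$ is a difference of regular operators, $\|b_{m+1}\|_n\lesssim\epsilon(Y)\|\tilde Q(b_m)\|_{n+2}$. Choose the orders $p$ in \eqref{split} backward in $m$, starting from $n=n_1$ at the last step. Then choose $T_0$ and $\mathbb W$ by Step 2, for the order needed at $m=0$. We have
\[
b_m=\tilde\pi(b_m)+\cD\tilde Q(b_m)+b_{m+1},\qquad\|b_m\|_{n_1}+\|\tilde\pi(b_m)\|_0\lesssim\epsilon(Y)^m .
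\]
For $m\ge1$, $b_m$ has zero time marginal. So (ii) holds with
\[
\sP_Y=\sum_{m<n_1}\tilde\pi(b_m),\qquad\sH_Y=\pi b_{n_1},\qquad\sT^0_Y=\sum_{m<n_1}\tilde Q(b_m)+\sQ b_{n_1}.\qedhere
\]
\end{proof}

The paths of the Markov chain $\sP$, interpolated linearly, are $i$-admissible curves.

\subsection{Rigidity away from interactions}
\begin{Def}
Let $R\ge2$. A point $Y$ is \emph{$R$-good} if for all $X$ with $|X-Y|\le R^{120}$ and all $X'$ with $|X'-X|\le1$, we have $R^{2000}\le t_X\le T-1$ and
\[
|v_j(X)|\le R^{-2000}\ (j\ne i),\qquad|h(X)|\le R^{-2000},\qquad|v_i(X)w_i(X')-w_i(X)v_i(X')|\le R^{-2000}.
\]
Otherwise $Y$ is \emph{$R$-bad}.
\end{Def}

\begin{Lem}\label{count}
On any $i$-admissible curve there are at most $CR^{n_*}$ $R$-bad points with integer time in $[-1,T]$.
\end{Lem}

\begin{proof}
The condition on $t_X$ fails for $O(R^{2000})$ such times. Suppose the condition on $v_j$ fails at time $t$. Then for $t\le t'\le t+1$,
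\[
\sum_{Z\in\Z^2,\ |Z|\le2R^{120}}v_j^\sharp\big((t',\gamma(t'))+Z\big)\ge R^{-2000}.
\]
Since $\|v_j\|_{(i)}\le\delta$, this happens for $O(R^{2240})$ times.

The last two quantities are Lipschitz in at most four variables, and their integrals are bounded in terms of $\fh$ and $\mathcal W$. So the points $X$ where one of them exceeds $R^{-2000}$ can be covered by $O(R^{10000})$ unit balls. Each ball accounts for $O(R^{120})$ times.
\end{proof}

\begin{Lem}\label{shock}
Let $Y$ be $R$-good, with $\epsilon(Y)\ge1/R$. Then there are $r\in[R^2,R^3]$, $a\in[R^{-1/2},C\delta^{1/2}]$, and a function $z=x-x_1-\sigma(t-t_1)$ with $|z|\le3r$ for $|X-Y|\le R$, such that in the region $\{|t-t_Y|\le R^9,\ |z|\le6r\}$,
\[
\epsilon\lesssim a^2,\qquad|\lambda_i(U)-\sigma|\lesssim a,\qquad(\lambda_i(U)-\sigma)\operatorname{sgn}z\le-ca\quad\text{if }|z|\ge C/a .
\]
\end{Lem}

\begin{proof}
Note that $R\gtrsim1/\delta$ is large. Let $B_r$ denote the ball of radius $r$ about $Y$. Below, $\eta$ is a small constant and $\delta$ is small in terms of $\eta$. The layer $e$ and the tails of kernels beyond distance $R$ are $O(R^{-100})$.

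\textbf{Step 1. One direction of propagation.} The vector field $\mathbf b=(v_i,w_i)$ has divergence $h_i$. Its second derivatives are bounded, so interpolation in the Wronskian bound gives $|\mathbf b\wedge\nabla\mathbf b|\lesssim R^{-1000}$ on $B_{R^{120}}$. Hence $\mathbf n=\mathbf b/|\mathbf b|$ satisfies $|\nabla\mathbf n|\lesssim R^{-800}$ where $|\mathbf b|\ge\frac12R^{-100}$.

Let $X\in B_{R^{11}}$ with $|\mathbf b(X)|\ge R^{-100}$. Follow the straight line through $X$ with direction $\mathbf n(X)$, for a length $R^{112}$ in both senses. As long as $|\mathbf b|\ge\frac12R^{-100}$, we have $|\mathbf n-\mathbf n(X)|\lesssim R^{-688}$ and
\[
\mathbf n(X)\cdot\nabla|\mathbf b|=h_i-|\mathbf b|\operatorname{div}\mathbf n+(\mathbf n(X)-\mathbf n)\cdot\nabla|\mathbf b|=O(R^{-688}).
\]
So these bounds hold on the whole segment. If two such points had $|\mathbf n(X)\wedge\mathbf n(X')|\ge R^{-100}$, their segments would cross, and $\mathbf n$ would have two values at the crossing. Therefore there is a unit vector $\mathbf n_0$ with
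\begin{equation}\label{dir}
|\mathbf b\wedge\mathbf n_0|\lesssim R^{-100}\quad\text{on }B_{R^{11}}.
\end{equation}

\textbf{Step 2. Choice of the scale.} We have $1/R\le\sup_{B_R}|\nabla U|$ and $|\nabla U|\le1$. So one of the radii $r=10^jR^2\le R^3$ satisfies
\[
\sup_{B_{10r}}|\nabla U|\le10a^2,\qquad\text{where }a^2:=\sup_{B_r}|\nabla U|=|\nabla U(X_1)|,\quad X_1=(t_1,x_1)\in\bar B_r .
\]
Differentiating \eqref{law} gives $(\p_t+\p_x\cA[0])\nabla U=\nabla e-\p_x(\cA[U]-\cA[0])\nabla U$. By \eqref{slave} with $l$ large,
\begin{equation}\label{flat}
|\nabla^2U|\le(Cl^{-1}+C_l\delta)a^2\le\eta a^2\quad\text{on }B_{9r}.
\end{equation}
So on $B_{8r}$ our operators act on $U_x$ as they act on constants at $U=0$, up to $O(\eta a^2)$. In particular $v=U_x+O(\eta a^2)$ and $w=AU_x+O(\eta a^2)$. Since the $v_j$ with $j\ne i$ are negligible,
\[
\p_xU_j=O(\eta a^2)\ \ (j\ne i),\qquad U_t=-\lambda_iU_x+O(\eta a^2),\qquad|\p_xU_i(X_1)|\gtrsim a^2 .
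\]
Evaluating \eqref{dir} at $X_1$ shows that $\mathbf n_0$ is parallel to $(1,\sigma)$, with $\sigma=\lambda_i+O(\eta)$.

\textbf{Step 3. The profile equation.} All components of $w-\sigma v$ are $O(R^{-100})$ on $B_{R^{11}}$. Applying $\cB^{-1}$, we get
\[
|U_t+\sigma U_x|+|\p_x(F[U]-\sigma U)|\lesssim R^{-100}\quad\text{on }B_{R^{10}}.
\]
By interpolation, $\nabla(U_t+\sigma U_x)=O(R^{-50})$. Thus $U$ and $\nabla U$ are functions of $z$ up to $O(R^{-40})$ in this ball. Together with $1/r\le a^2$, this gives $\epsilon\lesssim a^2$ in the stated region. It remains to study $U$ on the segment $t=t_1$, $|x-x_1|\le6r$.

Write $\hat\cA[0]=A+s\beta_0+\mathrm ik\beta_1+O(\Lambda^2)$. By \eqref{flat} and Taylor's formula,
\[
F[U]=F_E(U)+\beta_0U_t+\beta_1U_x+O(\eta a^2).
\]
The symbol $\hat S_i[0]$ agrees to first order with the diagonal entry of $\hat\cA[0]$. Hence $(\beta_1-\lambda_i\beta_0)_{ii}=-D_i$. So, with $\Phi(U)=F_E(U)-\sigma U-\mathrm{const}$, on the segment we have
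\[
\Phi_i(U)=D_i\p_xU_i+O(\eta a^2),\qquad\Phi_j(U)=O(a^2)\ \ (j\ne i).
\]
The equations $\Phi_j=0$, $j\ne i$, define a curve parametrized by $U_i$, with slope $O(\delta)$. The state $U$ lies within $O(a^2)$ of this curve, and $\p_{U_j}\Phi_i=O(\delta)$ for $j\ne i$. Let $\Psi$ be the restriction of $\Phi_i$ to the curve, and write $q(x)=U_i(t_1,x)$. Then
\begin{equation}\label{ode}
D_iq'=\Psi(q)+O(\eta a^2),\qquad\lambda_i(U)-\sigma=(1+O(\delta))\Psi'(q)+O(a^2).
\end{equation}
The second relation follows by differentiating $\Phi$ along the curve and applying the $i$-th left eigenvector. Moreover $\Psi''=\p_{U_i}\lambda_i(0)+O(\delta)$. By genuine nonlinearity we may assume $\Psi''\approx1$, after changing the sign of $U_i$ if necessary.

\textbf{Step 4. The profile is a Lax shock.} We know that $|\Psi(q)|\lesssim a^2$ on the segment, and that $\Psi_1:=\Psi(q(x_1))$ satisfies $|\Psi_1|\gtrsim a^2$. Since $a^2r\ge R$ and $|q|\le\delta$, the bound $|q'|\gtrsim a^2$ cannot persist over a length $r$.

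Suppose $\Psi_1>0$. By convexity and \eqref{ode}, $\Psi(q)\ge\Psi_1$ on one whole side of $x_1$, which is impossible. So $\Psi_1<0$.

While $q$ lies in the interval $I=\{\Psi\le\Psi_1/2\}$, we have $q'\le-ca^2$. Hence $q$ enters $I$ from above, crosses it, and does not return. In particular $\min\Psi\ge-Ca^2$. It follows that $|I|\approx a$, and that $|\Psi'|\approx a$ at the ends of $I$. The crossing takes a length $O(1/a)$. Before it $\Psi'(q)\ge ca$, and after it $\Psi'(q)\le-ca$. Finally $|\Psi'(q)|\lesssim a$, because $\Psi(q)-\min\Psi\lesssim a^2$. The lemma follows from \eqref{ode}.
\end{proof}

\subsection{Coalescence}
We consider two independent copies of the chain $\sP$, started on the same time level. They \emph{meet} when they occupy the same point.

\begin{Lem}\label{meet}
(i) Let $Y$ be $R$-good, with $\epsilon(Y)\ge1/R$. Two copies started within distance $R$ of $Y$ meet within $R^8$ steps, except with probability $O(e^{-cR})$.

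(ii) Let $R$ be large and let $Y\in\LL$ be $R^5$-good. A copy started at $Y$ and a copy started within distance $R$ of $Y$ meet within $R^{40}$ steps with probability at least $c$.
\end{Lem}

\begin{proof}
Let $\Delta$ be the difference of the two positions, and let $J_0$ be the length of $\mathbb W$. The increments of $\Delta$ are bounded by $J_0$, and their variance is bounded below. If $|\Delta|\le J_0$, the copies meet at the next step with probability at least $p_0^2$.

Suppose that $0<\Delta\le l$ initially, with $l$ large, and that the mean increments are at most $C_0/l$ in absolute value while $\Delta\le2l$. For a large $K$ depending on $C_0$, the quantity $e^{-K\Delta/l}$ then increases in mean by at least $cl^{-2}$ per step while $J_0<\Delta\le2l$. By optional stopping, the exit time from this range has mean $O(l^2)$, and the exit is downward with probability at least $e^{-K}-e^{-2K}$. Hence
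\begin{equation}\label{trial}
\text{the copies meet within }Cl^2\text{ steps with probability at least }c,
\end{equation}
where $c$ and $C$ depend on $C_0$.

For (i), we use Lemma \ref{shock} and \eqref{drift}. The mean increment of $z$ is $O(a)$. When $|z|\ge C/a$, it points toward $z=0$ and has size at least $ca$. Modify $\sP$ outside the region of Lemma \ref{shock} so that this holds everywhere. For small $c'$, the process $e^{c'a|z|}$ is a supermartingale while $|z|\ge3r$. So a copy leaves $\{|z|\le6r\}$ within $R^8$ steps with probability $O(R^8e^{-c'ar})=O(e^{-cR})$.

For the two copies, $z^2+z'^2$ decreases in mean by at least $1$ per step while $|z|+|z'|\ge C'/a$. So from any positions with $|z|,|z'|\le6r$, the pair reaches $|z|+|z'|\le C'/a$ in mean time $O(R^6)$. Then \eqref{trial} applies with $l=C'/a$. Thus each block of $CR^6$ steps succeeds with probability at least $c$, and (i) follows.

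For (ii), apply (i) at scale $R^5$ if $\epsilon(Y)\ge R^{-5}$. Otherwise $\epsilon\lesssim R^{-5/2}$ at all points within distance $CR^{5/2}$ of $Y$. During $R^{5/2}$ steps the mean increments of $\Delta$ are then $O(R^{-3/2})$, as long as $|\Delta|\le2R$. So \eqref{trial} applies with $l=R$ and $C_0=1$.
\end{proof}

\subsection{The exact Markov representation}
\begin{Prop}\label{rep}
There are kernels $\sQ,\sT$ with $\|\sQ\|_{n_0}+\|\sT\|_{n_0}\lesssim1$, and a chain $\sP$ as in Lemma \ref{markov}, with the following property. Let $\varphi,\psi\in L^1(t\le T)$ vanish for $t\le-1$ and satisfy $\cD\varphi=\psi$. Then, for $t\le T$,
\[
\varphi=\sQ\psi+\sT\zeta,\qquad\zeta=\sP\zeta+\gamma\ \text{ on }\LL,\qquad\|\gamma\|_{\ell^1}\lesssim\|\psi\|_{L^1}.
\]
\end{Prop}

\begin{proof}
Let $n_2=2n_0+4$, and use Lemma \ref{markov} with $n_1=8n_2+2$.

\textbf{Step 1. Transporting the error.} For $Y\in\LL$, the sequence $e_m=\|\sP^m\sH_Y\|_{\ell^1}$ is nonincreasing, and $e_0\le\delta$. Let $m_*=m_*(Y)\in[1,\infty]$ be the first $m$ with $e_m>\delta(1+m)^{-n_2}$. Define
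\[
\sT^1_Y=\sum_{m<m_*}\sP^m\sH_Y,\qquad\sE_Y=\sP^{m_*}\sH_Y,
\]
with $\sE_Y=0$ if $m_*=\infty$. Then
\[
(I-\sP)\sT^1=\sH-\sE,\qquad\|\sE_Y\|_{\ell^1}\le\delta m_*^{-n_2}.
\]
The chain has finite range, so $\|\sP^m\sH_Y\|_{2n_0}\lesssim\delta(1+m)^{2n_0}$. By Cauchy--Schwarz, $\|\sP^m\sH_Y\|_{n_0}\lesssim\delta(1+m)^{-2}$ for $m<m_*$. Hence $\|\sT^1\|_{n_0}\lesssim\delta$.

\textbf{Step 2. If $m_*<\infty$, then $Y$ is $R$-bad for $R=\lfloor m_*^{1/8}\rfloor$.} We have
\[
\delta R^{-8n_2}\lesssim e_{m_*}\le e_0\lesssim\delta^2\epsilon(Y)^{8n_2}.
\]
So $\epsilon(Y)\ge1/R$, and $R\gtrsim1/\delta$. Suppose $Y$ were $R$-good. The measure $\sH_Y$ has zero mass on each level. Up to an error $O(\delta R^{-n_1})$ in $\ell^1$, it is therefore a combination of differences $\delta_X-\delta_{X'}$, where $X,X'$ lie on one level within distance $R$ of $Y$, with coefficients of total size $O(\delta)$. Let two copies of the chain move together once they meet. Lemma \ref{meet}(i) then gives $e_{m_*}\lesssim\delta(R^{-n_1}+e^{-cR})$. This contradicts the lower bound for $e_{m_*}$.

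\textbf{Step 3. Conclusion.} Solve $(I-\sP-\sH)\zeta'=\pi\psi$ by induction on the time level. Then $\sQ\psi+\sT^0\zeta'$ solves the same equation as $\varphi$. The operator $\cD$ is a transport operator plus a bounded causal operator, so the two solutions coincide by Gronwall's inequality.

Put $\zeta=(I-\sT^1)\zeta'$ and $\sT=\sT^0(I-\sT^1)^{-1}$. Since $I-\sP-\sH=(I-\sP)(I-\sT^1)-\sE$, we have $\zeta=\sP\zeta+\gamma$ with $\gamma=\pi\psi+\sE\zeta'$. In particular,
\begin{equation}\label{paths}
|\zeta|\le\sum_{m\ge0}\sP^m|\gamma| .
\end{equation}
The right side is a superposition of the counting measures of paths of the chain, with total weight $\|\gamma\|_{\ell^1}$. Moreover $|\zeta'|\lesssim\la\cdot\ra^{-n_0}*|\zeta|$, and translates of admissible curves are admissible. By Lemma \ref{count}, the sum of $|\zeta'|$ over the $R$-bad points with $t\le T$ is $O(R^{n_*}\|\gamma\|_{\ell^1})$. By Step 2,
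\[
\|\sE\zeta'\|_{\ell^1}\lesssim\delta\sum_{R\ge2}R^{n_*-8n_2}\|\gamma\|_{\ell^1}\lesssim\delta\|\gamma\|_{\ell^1}.
\]
These norms are taken over $t\le T$ and are finite, so the last term can be absorbed.
\end{proof}

\subsection{Estimates of the waves and their interactions}
\begin{Prop}\label{acoustic}
Let $\bar\delta=\delta_0+\delta^{4/3}$. Then
\[
\sup_t\|v_\pm(t)\|_{L^1}+\|v_\pm\|_{(\mp)}\lesssim\bar\delta,\qquad\mathcal I+\mathcal W\lesssim\bar\delta^2 .
\]
\end{Prop}

\begin{proof}
By Propositions \ref{source} and \ref{rep},
\[
v_i=\sQ h_i+\sT\zeta,\qquad w_i=\sQ\cD w_i+\sT\tilde\zeta,
\]
with sources $\gamma,\tilde\gamma$ of size $O(\bar\delta)$ in $\ell^1$. On each level, $\zeta$ and $\tilde\zeta$ are $O(\bar\delta)$ in $\ell^1$. By \eqref{locb},
\[
v_i^\sharp\lesssim\la\cdot\ra^{-n_0}*(|\zeta|+|h|)+\Omega*h^\sharp .
\]
The integral of $h^\sharp$ along a line $t=\mathrm{const}$, or along an admissible curve, is $O(\fh)$. Curves of the two acoustic families are uniformly transversal. So \eqref{paths} gives the first estimate. It also gives, for $j\ne i$,
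\[
\int v_i^\sharp(X)v_j^\sharp(X+Z)\,dX\lesssim\|\gamma\|_{\ell^1}\|v_j\|_{(i)}+\fh\|v_j\|_{L^\infty}\lesssim\bar\delta\|v_j\|_{(i)} .
\]
By \eqref{Vcons} and Proposition \ref{contact}, $\|v_0\|_{(i)}\lesssim\bar\delta$. Hence $\mathcal I\lesssim\bar\delta^2$.

We turn to $\mathcal W$. The terms containing $\sQ$ are $O(\bar\delta^2)$, because $\sQ h_i$ and $\sQ\cD w_i$ are $O(\bar\delta)$ in $L^1$. Let
\[
\mathsf Z(Y,Y')=\zeta(Y)\tilde\zeta(Y')-\tilde\zeta(Y)\zeta(Y').
\]
Since $\|\sT\|_{n_0}\lesssim1$, the remaining term is at most $C\sum\la Y-Y'\ra^{-n_0}|\mathsf Z(Y,Y')|$.

First take $Y,Y'$ on one level. From one level to the next, $\mathsf Z$ evolves by $\sP\otimes\sP$, with sources of total size $O(\bar\delta^2)$. It vanishes on the diagonal. So $|\mathsf Z|$ is bounded by the occupation measure of two independent copies of the chain, started from these sources and killed when they meet.

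Consider the states with $|Y-Y'|\le R$ and $Y$ $R^5$-good. By Lemma \ref{meet}(ii), the killed pair visits them $O(R^{40})$ times in mean. The states with $Y$ $R^5$-bad contribute $O(R^{5n_*}\bar\delta^2)$, by \eqref{paths} and Lemma \ref{count}. Therefore
\begin{equation}\label{equal}
\sum_{t_Y=t_{Y'}\le T,\ |Y-Y'|\le R}|\mathsf Z(Y,Y')|\lesssim R^{5n_*}\bar\delta^2 .
\end{equation}

Next let $Y'$ lie $m\le R$ levels later than $Y$. Express $\zeta(Y')$ and $\tilde\zeta(Y')$ through $\sP^m$ and the intermediate sources. For each $m$, the sum over $|Y-Y'|\le R$ is then bounded by \eqref{equal} at scale $CR$, plus $O(R^2\bar\delta^2)$. So the sum over all pairs with $|Y-Y'|\le R$ is $O(R^{5n_*+1}\bar\delta^2)$. Since $n_0=5n_*+2$, summation over dyadic $R$ gives $\mathcal W\lesssim\bar\delta^2$.
\end{proof}

\section{The uniform bound on the total variation}\label{sec6}

\begin{proof}[Proof of Proposition \ref{ape}]
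Proposition \ref{source} gives $\fh\lesssim\bar\delta$. Proposition \ref{contact} and \eqref{Vcons} then give
\[
\|V\|_\cV+\|v_0\|_{(\pm)}+\sup_t\|v_0(t)\|_{L^1}\lesssim\bar\delta .
\]
Proposition \ref{acoustic} bounds the acoustic terms, $\mathcal I$ and $\mathcal W$. Since $U_x=\cB^{-1}v$, we get $\|U_x(t)\|_{L^1}\lesssim\bar\delta$.

Finally, $\p_xF[U]=\cA U_x\to0$ as $x\to-\infty$. So \eqref{law} gives $|U(t,-\infty)|\le\int\|e\|_{L^\infty}dt\lesssim\delta_0$, and hence $\|U\|_{L^\infty}\lesssim\bar\delta$.
\end{proof}

\begin{Rem}
The parameters are chosen in the following order. First come $\chi$ and $\kappa$. The exponents $n_*,n_0,n_2,n_1$ are absolute, and they determine $T_0$ and $\mathbb W$. Only finitely many operations on kernels are used, so one finite exponent $N$ in Lemma \ref{kin} suffices. We then fix $\ell$ and $\eta$, and choose $\delta$ last.
\end{Rem}

\section{Appendix}

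\subsection{Estimates on collision terms}
We use two known estimates. By \cite{Guo},
\begin{equation}\label{coer}
\la Lg,g\ra\ge c|(I-P)g|_\sigma^2 .
\end{equation}
By \cite[Proposition 2.2]{SZ}, for all $l\in\R$ and $b>0$,
\begin{equation}\label{tri}
|\la\la\xi\ra^{2l}\Gamma(g_1,g_2),g_3\ra|\le C|\la\xi\ra^{-b}g_1|_2\,|\la\xi\ra^lg_2|_\sigma\,|\la\xi\ra^lg_3|_\sigma .
\end{equation}
We also recall from \cite{Guo} that $\Gamma(\sqrt\mu,\cdot)$ is $\p_{\xi_i}(\sigma^{ij}\p_{\xi_j}\cdot)$ plus a potential, and that $\la\Gamma(\sqrt\mu,g),g\ra\le-|g|_\sigma^2+C|g|_2^2$.

Bounded Lipschitz functions are multipliers of $H_\sigma$, and $\Gamma(g_1,\cdot)$ is a differential operator. By a dyadic partition of unity, \eqref{tri} therefore holds with $\la\xi\ra^l$ replaced by any weight $W$ with $|\nabla_\xi\log W|\lesssim\la\xi\ra^{-1}$.

\subsection{Proof of Lemma \ref{kin}}
\textbf{Step 1. The resolvent.} Let $\mathbf k\in\R^3$, $\operatorname{Re}s\ge0$, $\Lambda=|s|+|\mathbf k|$ and $(s+\mathrm i\mathbf k\cdot\xi+L)z=b$. Put $z_1=(I-P)z$. By \eqref{coer}, $|z_1|_\sigma^2\lesssim|b|_{H_\sigma^*}|z|_\sigma$. Since $\ker L$ has finite dimension, $|(s+\mathrm i\mathbf k\cdot\xi)Pz|_2\gtrsim\Lambda|Pz|_2$. Testing the equation with $(s+\mathrm i\mathbf k\cdot\xi)Pz$ gives
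\[
|Pz|_2\lesssim|z_1|_\sigma+\Lambda^{-1}\big(|z_1|_\sigma+|b|_{H^*_\sigma}\big).
\]
Hence $|z|_\sigma\lesssim(1+\Lambda^{-2})|b|_{H^*_\sigma}$. The operator becomes coercive, and so invertible, when $P$ is added. By the Fredholm alternative it is itself invertible for $\Lambda>0$.

For $\Lambda\ge r_0$, the term $\kappa\hat\chi^2P$ is a small perturbation. For $\Lambda\le r_0$,
\[
\operatorname{Re}\la\hat\cT z,z\ra\ge c|z_1|_\sigma^2+\tfrac\kappa2|Pz|_2^2 .
\]
These two facts prove (ii). Nonzero transverse frequencies have $\Lambda\ge2\pi$. By the theorems of Plancherel and Paley--Wiener, $\cT:\cX\to\cY$ is an isomorphism with a causal inverse.

\textbf{Step 2. Weights.} For a large $K$ let $m=K^2+K|\xi|^2$, and let $W$ be one of
\[
W_1=\big(1+\la X-X_0\ra/m\big)^{-2},\qquad W_2=\big(m+\la X-X_0\ra\big)^{-N}.
\]
These weights play the role of the splitting in time and velocity of \cite{SG}. We have
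\[
|(\p_t+\xi_1\p_x)\log W|\lesssim K^{-1}\la\xi\ra^{-1},\qquad|\nabla_\xi\log W|\lesssim\min(K^{-1/2},\la\xi\ra^{-1}).
\]
For $|X-X'|\le4$, the functions $(W(X,\xi)/W(X',0))^{\pm1}-1$ and their gradients in $\xi$ are $O(K^{-1}\la\xi\ra^{2N+4})$. All these bounds persist under differentiation in $x$.

The first two bounds control the commutators of $W$ with the transport and with $\Gamma(\sqrt\mu,\cdot)$. The last one controls the commutators with $\Gamma(\cdot,\sqrt\mu)$ and $\chi*\chi*\bP$, since these operators absorb polynomial weights on both sides by \eqref{tri}. Thus $\|W\cT W^{-1}-\cT\|_{\cX\to\cY}\lesssim K^{-1/2}$. For $K$ large, and uniformly in $X_0$,
\begin{equation}\label{wlin}
\|W\cT^{-1}\fs\|_\cX\lesssim\|W\fs\|_\cY .
\end{equation}

\textbf{Step 3. The nonlinear equation.} The energy identity for the transport operator, with cutoffs on unit squares, gives
\begin{equation}\label{cell}
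\sum_{Y\in\Z^2}\|\la\xi\ra^{-1}z\|^2_{L^\infty_tH^2_\bx L^2_\xi(\text{square at }Y)}\lesssim\|z\|_\cX^2 .
\end{equation}
Since $H^2_\bx$ is an algebra, \eqref{tri} and \eqref{cell} give
\[
\|W\Gamma(g,z)\|_\cY\lesssim\tn g\,\|Wz\|_\cX,\qquad\|W_2\Gamma(z,g)\|_\cY\lesssim\|W_2z\|_\cX\,\tn g .
\]
In the second estimate we used $\la\xi\ra^{-2N}\lesssim\la X-X_0\ra^NW_2\lesssim1$, and \eqref{tri} with $b=2N+1$.

Now $\tn g\approx\sup_{X_0}\|W_1g\|_\cX$. Also $\|W_1\fs\|_\cY\lesssim\|\fs\|_*$, because $\la\xi\ra^{-3}W_1\lesssim\la X-X_0\ra^{-3/2}$. So $g\mapsto\cT^{-1}(\Gamma(g,g)+\fs)$ is a contraction on a small ball. Its fixed point $\GG\fs$ is holomorphic in $\fs$, causal and translation invariant.

The difference $z=g-g'$ of two solutions satisfies $\cT z=\Gamma(g,z)+\Gamma(z,g')+\fs-\fs'$. By \eqref{wlin}, $\|W_2z\|_\cX\lesssim\|W_2(\fs-\fs')\|_\cY$. Together with \eqref{cell} and Sobolev's inequality, this gives \eqref{local} at $X=X_0$.\qed

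\subsection{Positivity and the entropy inequality}
\begin{Lem}\label{pos}
Let $g$ solve \eqref{eqg} with $\tn g$ small, and let $f_0\ge0$. Then $f\ge0$, and in the sense of distributions on $t>0$,
\[
\p_t\int f\log f\,d\xi+\nabla_\bx\cdot\int\xi f\log f\,d\xi\le0 .
\]
\end{Lem}

\begin{proof}
The function $\psi=\sqrt\mu+g$ solves $(\p_t+\xi\cdot\nabla_\bx)\psi=\Gamma(\psi,\psi)$. Let $\psi^-$ be its negative part, and test the equation with $-W_1^2\psi^-$. Since $\Gamma(\psi,\cdot)$ is a differential operator in divergence form, the collision term equals
\[
\la\Gamma(\sqrt\mu+g,\psi^-),W_1^2\psi^-\ra\le-\big(\tfrac12-C\tn g\big)|W_1\psi^-|_\sigma^2+C|W_1\psi^-|_2^2 .
\]
Gronwall's inequality gives $\psi^-=0$.

Next test \eqref{landau} with $\log(1+f/\eta)$, a Lipschitz function of $f$, and add $1+\log\eta$ times the conservation of mass. As $\eta\to0$, the left side tends to the left side of the stated inequality. The right side is
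\[
-\int\frac{(\phi*f)\nabla_\xi f\cdot\nabla_\xi f}{f+\eta}\,d\xi+\int(\phi*\nabla_\xi f)\cdot\nabla_\xi f\,\frac f{f+\eta}\,d\xi,
\]
with convolutions in $\xi$. The first term converges monotonically. The second converges by dominated convergence, since $\nabla_\xi f$ is in a Gaussian weighted $L^2$ space. With $Z=\nabla_\xi f/f-\nabla_\xi f_*/f_*$, the limit is
\[
-\frac12\iint ff_*\,\phi(\xi-\xi_*)Z\cdot Z\,d\xi d\xi_*\le0 .\qedhere
\]
\end{proof}

\end{document}
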